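# The singularity probability of random combinatorial matrices at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q_{n,d}$ be the $n\times n$ matrix whose rows are independent uniform $0/1$ vectors with exactly $d$ ones. We determine the probability that $Q_{n,d}$ is singular, up to a factor $1+o(1)$, for every $d$. For $d\le n/2$, singularity is almost always caused by a zero column or by two equal rows. Above the singularity threshold we also determine the worst case over all integer perturbations $A+Q_{n,d}$. The proofs lift kernel vectors through the powers of a fixed prime. For matrices with independent, not necessarily identically distributed, entries from a fixed finite set, with atoms at most $\alpha$, the same method improves the Bourgain–Vu–Wood bound $(\sqrt\alpha+o(1))^n$ to the optimal $(\alpha+o(1))^n$.

## 1. Introduction

Let $\mathcal S$ be the set of vectors in $\{0,1\}^n$ with exactly $d$ ones, and let $Q=Q_{n,d}$ have $n$ independent rows, each uniform on $\mathcal S$. For $0<d<n$, the complement $\mathbf 1\mathbf 1^T-Q=Q(d^{-1}\mathbf 1\mathbf 1^T-I)$ has the same rank as $Q$. We therefore assume $1\le d\le n/2$. Put
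$$
p=\frac dn,\qquad B=\binom nd,\qquad \lambda=n(1-p)^n,\qquad \kappa=\binom n2\Big/\binom nd .
$$
Thus $\lambda$ is the expected number of zero columns, and $\kappa$ is the expected number of pairs of equal rows.

### Previous results

For $d=n/2$, Nguyen [14] proved that $Q$ is singular with probability $O(n^{-C})$ for every $C$. Ferber, Jain, Luh and Samotij [5] improved this to $\exp(-n^c)$, and Tran [18] to $e^{-cn}$. Jain, Sah and Sawhney [10] obtained the exponential rate $(1/2+o(1))^n$.

Aigner-Horev and Person [1] began the study of the sparse case. They proved the bound $O(n^{1/2}\log^{3/2}n/d)$, both for $Q$ and for $A+Q$, where $A$ is any integer matrix with $A\mathbf 1\ne-d\mathbf 1$. They conjectured that $Q$ is singular with probability $o(1)$ once $d\ge(1+\varepsilon)\log n$, and Ferber, Kwan and Sauermann [6] proved this. Li, Litvak and Yu [12] obtained least singular value estimates with failure probability $O(d^{-1/2})$ for $d\ge C\log n$. They also formulated a conjecture on the singularity probability in terms of zero columns, equal rows and equal columns [12, Section 8].

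For i.i.d. entries much more is known. Tikhomirov [17] found the exponential rate for sign matrices. Asymptotic formulas were proved for sparse Bernoulli matrices in [2, 13, 9], for fixed non-uniform finitely supported laws in [10, 11], and for uniform laws by Hu, Song and Wu [8]. To my knowledge, no asymptotic formula was known for $Q_{n,d}$ anywhere above the threshold $\log n$, and for $d=o(n)$ even the exponential rate was unknown.

### New results

**Theorem 1.** For every sequence $1\le d=d(n)\le n/2$,
$$
\mathbb P(Q_{n,d}\text{ is singular})=(1+o(1))\left(1-e^{-\lambda-\kappa}\right).
$$
Conditionally on being singular, $Q_{n,d}$ has a zero column or two equal rows with probability $1-o(1)$. Along any subsequence on which $d-\log n\to c\in\mathbb R$, its corank converges in distribution to a Poisson variable of mean $e^{-c}$.

In particular, the singularity probability tends to zero exactly when $d-\log n\to\infty$, and it is then
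$$
(1+o(1))\left[n\Big(1-\frac dn\Big)^n+\binom n2\Big/\binom nd\right].
$$
The two terms exchange dominance at $d=n/2-\frac34\log n+O(1)$. In Nguyen's case $d=n/2$, the probability is $(\sqrt{\pi/8}+o(1))\,n^{5/2}2^{-n}$.

The next theorem gives the sharp form of the perturbation theorem of [1]. There is no restriction on the size of the entries of $A$.

**Theorem 2.** Suppose that $d\le n/2$ and $d-\log n\to\infty$. Then
$$
\max_{A\in\mathbb Z^{n\times n},\ A\mathbf 1\ne-d\mathbf 1}\ \mathbb P(A+Q_{n,d}\text{ is singular})=(1+o(1))\Big(\frac{\lambda}{1-p}+\kappa\Big).
$$

The method also applies to independent entries.

**Theorem 3.** Fix $\alpha\in(0,1)$. Let $M$ be an $n\times n$ matrix with independent entries satisfying one of the following conditions.

(a) The entries are integers and, for a fixed prime $q$, each entry takes each residue modulo $q$ with probability at most $\alpha$.

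(b) The entries lie in a fixed finite set $S\subset\mathbb C$, and each entry takes each value with probability at most $\alpha$.

Then $\mathbb P(M\text{ is singular})\le(\alpha+o(1))^n$, uniformly over the laws of the entries.

Under (b), Bourgain, Vu and Wood [3, Corollary 1.2] proved the bound $(\sqrt\alpha+o(1))^n$. The base $\alpha$ is optimal, since a row may vanish with probability $\alpha^n$. Part (a) extends Tikhomirov's bound $(1/2+o(1))^n$ to every integer translate of a random sign matrix.

### Method

We follow a kernel vector $u$ modulo $q,q^2,q^3,\dots$ and stop at the first modulus $N$ at which the inner product of $u$ with a random row has an atom larger than $3/N$. All atoms are then still at most $3q/N$. A moment computation shows that only $e^{-\omega(n)}N^n$ residue vectors can stop at $N$, so a union bound excludes them all.

This is an arithmetic analogue of Tikhomirov's threshold and "inversion of randomness" argument [17]. Reduction modulo $q^j$ is exact, so we need no nets, rounding or norm bounds. This is what lets us treat all densities and all integer perturbations.

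Hu, Song and Wu [8] use high Fourier moments over the reals. Two ingredients of our treatment of $d$ close to $n/2$ appear in their work: moments of order about $n/\log n$, and the support structure that we call tame. We also use Odlyzko's projection argument [15], Halász's application of Hölder's inequality [7], and averaging over rows as in [16].

**Conventions.** All random variables are discrete, $n$ is large, and $e(x)=\exp(2\pi ix)$. We write $\mathbb Z_q$ for the $q$-adic integers. Outside Theorem 3(b), ordinary integers would suffice. A quantity is $e^{-\omega(n)}$ if it is eventually smaller than $e^{-Cn}$ for every $C$.

## 2. The lifting lemma

Fix a prime $q$ and an even integer $r\ge2$. For an $r\times n$ matrix $R$ and a power $N$ of $q$, let
$$
Z_N(R)=\#\{\xi\in((\mathbb Z/N)^\times)^r:\ \xi R\equiv0\pmod N\}.
$$
This counts the relations among the rows in which *every* coefficient is a unit. For a random vector $X\in\mathbb Z_q^n$, let $R$ have $r$ independent copies of $X$ as its rows, and define
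$$
E_j(X)=\mathbb E\,Z_{q^j}(R),\qquad \rho_j(X,u)=\max_b\,\mathbb P(X\cdot u\equiv b \bmod q^j).
$$

**Lemma 4 (lifting).** Let $M$ have independent rows $X_1,\dots,X_n\in\mathbb Z_q^n$. Fix $A\in\mathbb Z_q^{n\times n}$, $w\in\mathbb Z_q^n$ and $1\le j_0\le J$. Suppose that
$$
\sum_{j_0<j\le J}E_j(X_i)^{1/r}\le\eta\qquad\text{for every }i.
$$
Then, outside an event of probability at most $nJq^{2J}(3q)^n\eta^r$, every $u\in\mathbb Z_q^n$ with
$$
(A+M)u\in\mathbb Z_qw\qquad\text{and}\qquad\max_i\rho_{j_0}(X_i,u)\le2q^{-j_0}
$$
satisfies $\max_i\rho_J(X_i,u)\le3q^{-J}$.

*Proof.* Fix a row $X=X_i$ and a level $j\in(j_0,J]$. For $j_0<h\le j$ put
$$
\Delta_h(u,b)=q^h\,\mathbb P(X\cdot u\equiv b\bmod q^h)-q^{h-1}\,\mathbb P(X\cdot u\equiv b\bmod q^{h-1}).
$$
By Fourier inversion,
$$
\Delta_h(u,b)=\sum_{\xi\in(\mathbb Z/q^h)^\times}\mathbb E\,e\big(\xi(X\cdot u-b)/q^h\big).
$$
Take $(u,b)$ uniform in $(\mathbb Z/q^j)^{n+1}$ and expand $\Delta_h^r$ using $r$ independent copies of $X$. Averaging over $(u,b)$ keeps exactly the terms with $\xi R\equiv0$ and $\sum_l\xi_l\equiv0$ modulo $q^h$. Hence $\mathbb E_{u,b}\Delta_h^r\le E_h(X)$. The inequalities of Minkowski and Markov give
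$$
\mathbb P_{u,b}\Big(\sum_{j_0<h\le j}\Delta_h(u,b)\ge1\Big)\le\eta^r .
$$
This sum telescopes. If $\rho_{j_0}(X,u)\le2q^{-j_0}$ and $\rho_j(X,u)>3q^{-j}$, then it exceeds $1$ for some $b$. So at most $q^{j(n+1)}\eta^r$ vectors $u$ modulo $q^j$ have these two properties.

Now suppose that $u$ violates the conclusion. Let $j>j_0$ be minimal with $\max_i\rho_j(X_i,u)>3q^{-j}$. There are at most $nq^{j(n+1)}\eta^r$ possibilities for $u$ modulo $q^j$. By minimality, each of them satisfies
$$
\rho_j(X_i,u)\le\rho_{j-1}(X_i,u)\le3q^{1-j}\qquad\text{for all }i.
$$
For each such $u$ and each $t\in\mathbb Z/q^j$, independence of the rows gives
$$
\mathbb P\big((A+M)u\equiv tw\bmod q^j\big)\le(3q^{1-j})^n .
$$
Sum over $u$, $t$ and $j$. ∎

In our applications $q$ is fixed, $q^J=e^{O(n)}$ and $\eta^r=e^{-\omega(n)}$. The exceptional event then has probability $e^{-\omega(n)}$.

## 3. Three elementary tools

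**Lemma 5 (projection).** Let $V$ be an affine subspace of dimension $s$ in $\mathbb F^n$, for any field $\mathbb F$. Then $V$ contains at most $2^s$ points of $\{0,1\}^n$, and at most $\sum_{i\le d}\binom si$ points of $\mathcal S$. A random vector with independent coordinates whose atoms are at most $\alpha$ lies in $V$ with probability at most $\alpha^{n-s}$.

*Proof.* On $V$, some $s$ coordinates determine all the others. ∎

**Lemma 6 (small moduli).** Let $N_0$ be a power of $q$. Let $y_1,\dots,y_m$ be independent, each taking each residue modulo $q$ with probability at most $1-\beta$.

(i) If $\xi\not\equiv0\pmod{N_0}$, then $|\mathbb E\,e(\xi y_1/N_0)|\le1-4\beta/N_0^2$.

(ii) If $\beta m\ge N_0^3$ and $\xi_1,\dots,\xi_m$ are units, then $\sum_l\xi_ly_l$ takes each residue modulo $N_0$ with probability at most $2/N_0$.

*Proof.* Let $y'$ be an independent copy of $y_1$. Then $y_1-y'$ is a unit with probability at least $\beta$. Since $1-\cos2\pi x\ge8\operatorname{dist}(x,\mathbb Z)^2$,
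$$
|\mathbb E\,e(\xi y_1/N_0)|^2=\mathbb E\cos\big(2\pi\xi(y_1-y')/N_0\big)\le1-8\beta/N_0^2 .
$$
This gives (i). By Fourier inversion, the probability in (ii) is at most $1/N_0+e^{-4N_0}\le 2/N_0$. ∎

For an $r\times n$ matrix $R$ with $r\le n$, let $\mathcal K_L$ be the property that, for some set of $r$ columns, at most $L$ vectors $\xi\in(\mathbb Z/N)^r$ annihilate all these columns. It implies $Z_N(R)\le L$.

**Lemma 7 (counting relations).**

(i) If $R$ has rank $r-k$ modulo $q$, then $\mathcal K_L$ holds with $L=N^k$.

(ii) If $R$ is a $0/1$ matrix of rank $s=r-k$ over $\mathbb Q$, then $\mathcal K_L$ holds with $L=N^kn^{s/2}$.

(iii) Suppose that $R$ has independent columns, and that $\mathbb P(\xi\cdot y\equiv0\bmod N)\le\theta$ for each column $y$ and each $\xi\in((\mathbb Z/N)^\times)^r$. Then
$$
\mathbb E\big[Z_N(R)\,1_{\mathcal K_L}\big]\le2^nL\,\theta^{n-r}.
$$

*Proof.* For (i) and (ii), take a square submatrix $D$ of order $s=r-k$ that is nonsingular over the relevant field. Fix the $k$ coordinates of $\xi$ outside the rows of $D$. The remaining coordinates $\xi'$ satisfy a system $\xi'D\equiv b\pmod N$.

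In (i) this system has one solution. In (ii), the kernel and cokernel of $D$ on $(\mathbb Z/N)^s$ have the same size, and the cokernel is a quotient of $\mathbb Z^s/\mathbb Z^sD$. So there are at most $|\det D|\le n^{s/2}$ solutions, by Hadamard's inequality.

For (iii), choose the $r$ columns and expose them. Each of the at most $L$ candidates with unit coordinates annihilates the other columns with probability at most $\theta^{n-r}$. ∎

## 4. Proof of Theorem 3

Cassels' embedding theorem [4] states the following. Given a finitely generated field of characteristic zero and finitely many nonzero elements of it, there is a prime $q$ and an embedding of the field into $\mathbb Q_q$ that sends these elements to units. Apply it to $\mathbb Q(S)$ and the nonzero elements of $S\cup(S-S)$. This reduces (b) to (a) with entries in $\mathbb Z_q$, which we now prove.

Fix $0<\varepsilon<1/10$ and let $r=2\lfloor\varepsilon n/200\rfloor$. Let $N_0=q^{j_0}$ and $q^J$ be the largest powers of $q$ not exceeding $n^{1/8}$ and $\alpha^{-(1-2\varepsilon)n}$, respectively.

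Let $N=q^j$ with $j_0<j\le J$, and let $R$ consist of $r$ independent copies of a row $X_i$ of $M$. Let $z_k$ be the contribution to $E_j(X_i)$ of the event that $R$ has rank $r-k$ modulo $q$. On this event, $k$ rows lie in the span of their predecessors modulo $q$. Lemmas 5 and 7(i) give
$$
z_k\le2^r(N\alpha^{n-r})^k\le2^n\alpha^{\varepsilon nk}.
$$
By Lemma 6(ii), Lemma 7(iii) applies with $\theta=2/N_0\le n^{-1/9}$, so also
$$
z_k\le2^n\alpha^{-nk}n^{-(n-r)/9}.
$$
Use the first bound if $\alpha^{-k}\ge n^{1/20}$, and the second otherwise. In both cases $z_k\le2^nn^{-\varepsilon n/20}$. Hence $E_j(X_i)\le n^{-4r}$. Since $J=O(n)$, Lemma 4 applies with $A=0$, $w=0$ and $\eta=n^{-2}$.

If $M$ is singular, it has a kernel vector $u\in\mathbb Z_q^n$ that is nonzero modulo $q$. There are $e^{o(n)}$ nonzero vectors in $\mathbb F_q^n$ with support of size at most $\sqrt n$. Each lies in the kernel modulo $q$ with probability at most $\alpha^n$. If $u$ has larger support modulo $q$, then Lemma 6(ii) gives $\rho_{j_0}(X_i,u)\le2/N_0$ for all $i$. By Lemma 4, outside an event of probability $e^{-\omega(n)}$, we then have $\rho_J(X_i,u)\le3q^{-J}$ for all $i$.

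Finally, some row $X_i$ lies in the span of the others. Condition on the other rows. If they annihilate a vector $u$ with $\rho_J(X_i,u)\le3q^{-J}$, fix one such vector. For $X_i$ to lie in their span we need $X_i\cdot u=0$, which has probability at most $3q^{-J}$. Therefore
$$
\mathbb P(M\text{ is singular})\le e^{o(n)}\alpha^n+e^{-\omega(n)}+3qn\,\alpha^{(1-2\varepsilon)n}.
$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 5. Moment estimates for rows of fixed weight

In Sections 5–7 we assume $d\to\infty$ and take $q=3$. Let $X$ be uniform on $\mathcal S$, and let $Y$ have $n$ independent Bernoulli$(p)$ coordinates. Stirling's formula gives
$$
\mathbb P(Y\in\mathcal S)=Bp^d(1-p)^{n-d}\ge1/d. \tag{1}
$$
So, in an upper bound for the expectation of a nonnegative function, we may replace $m$ independent copies of $X$ by copies of $Y$ at the cost of a factor $d^m$.

Define
$$
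N_*=\begin{cases}(1-p)^{-n}e^{d/100}&\text{if }p\le0.49,\\ B/n^{1.6}&\text{if }p>0.49.\end{cases}
$$
Let $N_0=3^{j_0}$ and $3^J$ be the largest powers of $3$ not exceeding $d^{1/8}$ and $N_*$, respectively. Note that $N_*\le e^{2d}$, that $j_0<J\le 2d$, and that $2/N_0\le d^{-1/9}$.

**Proposition 8.** There is an even $r$ such that $\eta=\sum_{j_0<j\le J}E_j(X)^{1/r}$ satisfies $\eta^r=e^{-\omega(n)}$.

Throughout the proof, $N=3^j$ with $j_0<j\le J$, and the rows $X_1,\dots,X_r$ of $R$ are independent copies of $X$.

### 5.1. The case $p\le0.49$

Let $r$ be the largest even integer not exceeding $10^{-5}n$. Put $z=\frac{51}{49}\cdot\frac p{1-p}$, so that $z\le\min(1,3p)$. By Lemma 5 and (1), the probability that $X$ lies in a given subspace of $\mathbb F_3^n$ of dimension at most $r$ is at most
$$
\tau:=\frac1B\sum_{i\le d}\binom ri\le\frac{z^{-d}(1+z)^r}B\le d\,(1-p)^n\Big(\frac{49}{51}\Big)^de^{3pr}.
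$$
Since $\log(51/49)>0.04$ and $pr\le10^{-5}d$, we have $N\tau\le e^{-d/50}$.

Let $z_k$ be the contribution to $E_j(X)$ of the event that $R$ has rank $r-k$ modulo $3$. Exposing the rows in turn and using Lemma 7(i) gives
$$
z_k\le2^r(N\tau)^k\le2^ne^{-dk/50}.
$$
Alternatively, replace all $r$ rows by Bernoulli rows. Since $pr\ge N_0^3$, Lemmas 6(ii) and 7 give
$$
z_k\le d^r\,2^n\,e^{2dk}\,d^{-(n-r)/9}.
$$
Use the first bound if $dk\ge(n\log d)/100$, and the second otherwise. In both cases $z_k\le2^nd^{-n/5000}$. Hence $E_j(X)\le d^{-n/10^4}\le d^{-10r}$. As $J\le2d$, we get $\eta\le d^{-8}$, and so $\eta^r=e^{-\omega(n)}$.

### 5.2. The case $p>0.49$

Let $r=2\lfloor n\sqrt{\log\log n}/\log n\rfloor$. Call a quantity *negligible* if it is at most $(\log n)^{-cn}$ for an absolute constant $c>0$. Since $r\log n=o(n\log\log n)$, a negligible quantity stays negligible when multiplied by $e^{O(n)}n^{O(r)}$. Its $r$th root is at most $n^{-3}$.

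Suppose that $s\le r$ and that $X_1,\dots,X_s$ are linearly independent over $\mathbb Q$. Put
$$
\mathcal C=\Big\{a\in\mathbb Q^s:\ \sum_la_lX_l\in\{0,1\}^n\Big\},\qquad T=|\mathcal C|.
$$
By Lemma 5, an $h$-dimensional subspace of $\mathbb Q^s$ contains at most $2^h$ elements of $\mathcal C$.

Call such a tuple *tame* if there is a set $U\subseteq[s]$ with $|U|\le\sqrt{\log n}$ such that every $a\in\mathcal C$ has at most one nonzero coordinate outside $U$. In that case $T\le n2^{|U|+1}\le n^{1.01}$. Call a tuple *wild* if it is linearly independent and not tame.

**Lemma 9.** $\mathbb E[T^r1_{\mathrm{wild}}]$ is negligible, uniformly in $s\le r$.

*Proof.* Let $y$ have $s$ independent Bernoulli$(p)$ coordinates. For $\theta\le1$, call a rational $h\times s$ matrix $G$ *$\theta$-rare* if $\mathbb P(Gy\in\{0,1\}^h)\le\theta$. We use two facts.

First, the probability that $X_1,\dots,X_s$ are linearly independent and some $\theta$-rare $h\times s$ matrix has all its rows in $\mathcal C$ is at most
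$$
n^r\,2^n\,2^{hr}\,\theta^{n-r}. \tag{2}
$$
To see this, pass to Bernoulli rows, choose $s$ columns forming an invertible matrix $D$, and expose them. Since $GD$ is a $0/1$ matrix, there are at most $2^{hs}$ candidates for $G$. Each of the other $n-s$ columns must be mapped by $G$ into $\{0,1\}^h$.

Second, put $\varphi(x)=|1-p+pe(x)|$. If $G$ is invertible on each of $t$ disjoint sets $I_1,\dots,I_t$ of $h$ columns, then
$$
\max_b\mathbb P(Gy=b)\le\Big(\int_0^1\varphi^t\Big)^h. \tag{3}
$$
Indeed, after clearing denominators, the probability is at most $\int_{[0,1]^h}\prod_i\prod_{l\in I_i}\varphi(x\cdot G_l)\,dx$, where $G_l$ is the $l$th column. Apply Hölder's inequality to the product over $i$, and use that a nonsingular integer matrix preserves Haar measure on the torus.

*Step 1: the probability of being wild is negligible.* Put $t=\lfloor(\log n)^{1/4}\rfloor$. If some $a\in\mathcal C$ has more than $t$ nonzero coordinates, then the one-row matrix $a$ is $O(t^{-1/2})$-rare by (3).

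Otherwise, since $t^2\le\sqrt{\log n}$, wildness lets us choose $a_1,\dots,a_t\in\mathcal C$ such that each has two nonzero coordinates outside the supports of its predecessors. Given all other coordinates of $y$, these two make $a_i\cdot y$ take at least three values. So $a_i\cdot y\notin\{0,1\}$ with conditional probability at least $p^2$. The matrix with rows $a_1,\dots,a_t$ is therefore $(1-p^2)^t$-rare, and hence $O(t^{-1/2})$-rare.

Since $tr=o(n)$, the bound (2) is negligible in both cases. It follows that $\mathbb E[T^r1_{\mathrm{wild}}1_{T\le n^4}]$ is negligible.

*Step 2: the case $T>n^4$.* Let $h\ge0$ be maximal such that some $h\times s$ matrix $G$ with rows in $\mathcal C$ is invertible on each of four disjoint column sets $I_1,\dots,I_4$. Let $I$ be their union. For $a\in\mathcal C$, let $a^{(i)}$ be $a$ minus the combination of rows of $G$ that agrees with $a$ on $I_i$.

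Suppose that each $a^{(i)}$ had at least four nonzero coordinates outside $I$. We could then choose distinct $l_1,\dots,l_4\notin I$ with $a^{(i)}_{l_i}\ne0$. Appending $a$ to $G$, and $l_i$ to $I_i$, would contradict maximality. Hence each $a\in\mathcal C$ lies in the span of the rows of $G$, the $4h$ coordinate vectors indexed by $I$, and at most three further coordinate vectors. Thus
$$
T\le n^32^{5h+3}.
$$
If $T>n^4$, then $n<2^{5h+3}$, so $h\ge\frac15\log n$ and $T\le2^{32h}$.

We have $\int_0^1\varphi^4=(1-2p(1-p))^2+2p^2(1-p)^2<0.4$. By (3), $G$ is $0.8^h$-rare. By (2), the case $T>n^4$ contributes at most
$$
\sum_{h\ge(\log n)/5}n^r\,2^n\,2^{33hr}\,0.8^{h(n-r)}.
$$
This is negligible because $r=o(n)$. ∎

We now bound $E_j(X)$. Let $\mathcal B_s$ be the event that $X_1,\dots,X_s$ form a basis of the rational row space of $R$. By symmetry,
$$
E_j(X)\le2^r\max_s\mathbb E[Z_N(R)1_{\mathcal B_s}].
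$$
Fix $s$, and put $k=r-s$ and $m=\lceil\sqrt n\rceil$. On $\mathcal B_s$, Lemma 7(ii) gives $Z_N(R)\le N^kn^{s/2}$. Given linearly independent $X_1,\dots,X_s$, the event $\mathcal B_s$ has probability at most $(T/B)^k$. Recall that $N/B\le n^{-1.6}$. There are three cases.

*Wild bases.* These contribute at most $n^{r/2}\,\mathbb E[T^r1_{\mathrm{wild}}]$, which is negligible.

*Tame bases with $s\le k+2m$.* Here $k\ge r/2-m\ge r/3$. The contribution is at most
$$
N^kn^{k/2+m}(n^{1.01}/B)^k\le n^m(n^{1.51}N/B)^{r/3}.
$$

*Tame bases with $s>k+2m$.* Expand the last $k$ rows in the basis. Each expansion uses at most one basis row outside $U$, so at least $m$ basis rows are never used. At the cost of a factor $2^r$, assume that these are $X_1,\dots,X_m$.

The last $k$ rows then lie in the span of $X_{m+1},\dots,X_s$, and this span contains at most $n^{1.01}$ points of $\mathcal S$. This event depends only on $X_{m+1},\dots,X_r$ and has probability at most $(n^{1.01}/B)^k$. Condition on these rows, and replace $X_1,\dots,X_m$ by Bernoulli rows. The columns are now independent. Since $pm\ge N_0^3$, Lemma 6(ii) shows that Lemma 7(iii) applies with $\theta=d^{-1/9}$ and $L=N^kn^{r/2}$. The contribution is at most
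$$
2^r\,(n^{1.01}N/B)^k\,d^m\,2^n\,n^{r/2}\,d^{-(n-r)/9},
$$
which is negligible.

Since $n^{m/r}\to1$, we conclude that
$$
E_j(X)^{1/r}\le3\,(n^{1.51}3^j/B)^{1/3}+n^{-2}.
$$
Summing over $j\le J$ gives $\eta=O(n^{-0.03})$. As $r\log n/n\to\infty$, we have $\eta^r=e^{-\omega(n)}$. This proves Proposition 8. ∎

## 6. Spread kernel vectors

Fix an integer matrix $A$ with $A\mathbf 1\ne-d\mathbf 1$. All estimates below are uniform in $A$. The vector $(A+Q)\mathbf 1=A\mathbf 1+d\mathbf 1$ is deterministic and nonzero. Let $w$ be a primitive integer vector proportional to it, and put $\delta=10^{-3}$.

Every nonzero $v\in\ker_{\mathbb Q}(A+Q)$ is nonconstant. Let $u(v)$ be a primitive integer vector proportional to $v-v_1\mathbf 1$. Its first coordinate is zero, so it is nonconstant modulo $3$. Moreover,
$$
(A+Q)\,u(v)\in\mathbb Qw\cap\mathbb Z^n=\mathbb Zw .
$$
Call $v$ *spread* if no residue class modulo $3$ contains more than $(1-\delta)n$ coordinates of $u(v)$. Let $\mathcal P$ be the event that some two rows of $A+Q$ are linearly dependent.

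**Proposition 10.** The probability that $A+Q$ has a spread kernel vector and $\mathcal P$ fails is $o(\lambda+\kappa)$.

*Proof.* We first check the initial condition of Lemma 4. Let $u$ be a fixed integer vector with at most $(1-\delta)n$ coordinates in each class modulo $3$, and let $\xi\not\equiv0\pmod{N_0}$. Lemma 6(i), applied to a uniformly random coordinate of $u$, gives
$$
\Big|\frac1n\sum_le(\xi u_l/N_0)\Big|\le1-\frac{4\delta}{N_0^2}.
$$
Write $1_{Y\in\mathcal S}=\int_0^1e(x(Y\cdot\mathbf 1-d))\,dx$. Using (1) and the inequality $|1-p+pz|\le\exp(-\frac p2(1-\operatorname{Re}z))$ for $|z|=1$, we get
$$
|\mathbb E\,e(\xi X\cdot u/N_0)|\le d\max_x\prod_l|1-p+pe(x+\xi u_l/N_0)|\le d\,e^{-2\delta d/N_0^2}\le\frac1{N_0}.
$$
Hence $\rho_{j_0}(X,u)\le2/N_0$.

Put $\rho(v)=\max_b\mathbb P(X\cdot v=b)$. Since $X\cdot\mathbf 1$ is constant, $\rho(v)=\rho(u(v))\le\rho_J(X,u(v))$. By Lemma 4 and Proposition 8, outside an event of probability $e^{-\omega(n)}$, every spread kernel vector satisfies
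$$
\rho(v)\le9/N_* .
$$
The exceptional probability is $o(\lambda)$, because $\lambda\ge2^{-n}$.

Let $\mathcal D_i$ be the event that row $i$ of $A+Q$ lies in the span of the other rows, and that those rows annihilate some $v$ with $\rho(v)\le9/N_*$. Conditioning on the other rows gives $\mathbb P(\mathcal D_i)\le9/N_*$. If $p\le0.49$, a union bound finishes the proof, since $9n/N_*=9\lambda e^{-d/100}$.

Suppose that $p>0.49$, and consider a minimal dependent set of $t$ rows. As $\mathcal P$ fails, $t\ge3$. If $t\ge n^{0.9}$, then at least $n^{0.9}$ of the events $\mathcal D_i$ occur. By Markov's inequality, this has probability at most $9n^{0.1}/N_*=9n^{1.7}/B=o(\kappa)$.

For $3\le t<n^{0.9}$, choose the $t$ rows, pass to Bernoulli rows, and choose $t-1$ columns on which they have rank $t-1$. This costs a factor at most $n^{3t}$. These columns determine the linear relation up to scaling, and all its coefficients must be nonzero. An equation $a_1y_1+a_2y_2+a_3y_3=b$ with nonzero coefficients has at most three solutions in $\{0,1\}^3$, by the Erdős–Littlewood–Offord inequality. So each remaining column satisfies the relation with probability at most $3(0.51)^3<0.4$. The sum over $t$ is at most $(0.4+o(1))^n=o(\kappa)$. ∎

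**Lemma 11.** $\mathbb P(\mathcal P)\le(1+o(1))\kappa$.

*Proof.* A zero row occurs with probability at most $n/B=o(\kappa)$.

Let $A_i$ be the $i$th row of $A$. We claim that $A_i+\{0,1\}^n$ contains at most one pair $\{x,cx\}$ of distinct, nonzero, proportional vectors. In each coordinate, either both vectors vanish, or they take the two allowed values, which are then consecutive nonzero integers. The first alternative holds exactly where $0$ is an allowed value. The second forces $c>0$, so we may label the pair with $c>1$. Then $x$ takes the allowed value of smaller modulus in every coordinate. This determines the pair.

Consequently every line through the origin contains at most one nonzero point of $A_i+\mathcal S$, apart from at most one exceptional line, which contains two. Another row lies on that line with probability at most $2/B$, by Lemma 5. So two given rows are nonzero and proportional with probability at most $B^{-1}+2B^{-2}$. Sum over pairs. ∎

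## 7. Sparse vectors modulo 3

Let $\mathcal F_s$ be the event that $(A+Q)u\in\mathbb F_3w$ for some $u\in\mathbb F_3^n$ with exactly $s$ nonzero coordinates. If a nonzero kernel vector $v$ is not spread, then $\mathcal F_s$ occurs for some $1\le s\le\delta n$. To see this, subtract the most frequent residue from every coordinate of $u(v)$.

**Proposition 12.** Suppose that $\lambda=O(1)$. Then $\mathbb P(\mathcal F_1)\le\lambda/(1-p)$, and for every fixed $s_0\ge2$,
$$
\sum_{s_0\le s\le\delta n}\mathbb P(\mathcal F_s)\le3\sum_{s\ge s_0}\frac{(16\lambda)^s}{s!}+o(\lambda+\kappa).
$$

*Proof.* Each column of $Q$ has independent Bernoulli$(p)$ entries. The event $\mathcal F_1$ requires some column to lie on a prescribed affine line. So Lemma 5 gives $\mathbb P(\mathcal F_1)\le n(1-p)^{n-1}$.

Write $b_m(t)=\mathbb P(\operatorname{Bin}(m,p)=t)$. The identity
$$
m\,b_{m-1}(t)=(m-t)\,b_m(t)+(t+1)\,b_m(t+1)
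$$
gives $\max b_{m-1}\le\frac{m+1}m\max b_m$. Also $\max b_n=b_n(d)$. So on any $s\le\delta n$ coordinates, the law of $X$ has density at most
$$
\frac{\max b_{n-s}}{b_n(d)}\le\frac{n+1}{n-s+1}\le e^{2s/n}
$$
with respect to the law of $Y$.

If $u\in\mathbb F_3^n$ has support of size $s$, then Fourier inversion bounds every atom of $Y\cdot u$ by
$$
g_s=\frac{1+2\sigma^s}3,\qquad\text{where }\sigma=\sqrt{1-3p(1-p)}\in[\tfrac12,e^{-3p/4}].
$$
A union bound over $u$ and the three multiples of $w$, together with $2e^2<15$, gives
$$
\mathbb P(\mathcal F_s)\le3\binom ns15^sg_s^n. \tag{4}
$$
Note that $g_2=1-p-p(1-2p)\le1-p$. For $s\ge3$,
$$
g_2-g_s=\tfrac23\sigma^2(1-\sigma^{s-2})\ge\tfrac16(1-e^{-sp/4})\ge\tfrac1{30}\min(sp,1).
$$
Hence $g_s^n\le(1-p)^n\exp(-\min(sd,n)/30)$ for $s\ge3$.

*Terms with $s\ge3$ and $\log(41n/s)\le d/60$.* Since $s\le10^{-3}n$, we also have $s\log(41n/s)\le n/60$. Therefore
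$$
\binom ns15^s\le(41n/s)^s\le\exp(\min(sd,n)/60).
$$
By (4), these terms sum to at most $3\lambda e^{-d/60}=o(\lambda)$.

*The remaining terms when $d>\log^2n$.* Only $s=2$ remains, and it contributes $O(n^2g_2^n)$. If $1-2p\ge n^{-1/2}$, then $d(1-2p)\ge\frac12\log^2n$, so
$$
n^2g_2^n\le n\lambda e^{-d(1-2p)}=o(\lambda).
$$
Otherwise $g_2=\frac12(1+(1-2p)^2)\le\frac12(1+\frac1n)$. Then $n^2g_2^n=O(n^22^{-n})=o(\kappa)$, because $B=O(2^n/\sqrt n)$.

*The remaining terms when $d\le\log^2n$.* Here $\lambda=(1+o(1))ne^{-d}$, so $d\ge\log n-O(1)$. Only terms with $s\le n/\log^5n$ remain. For these, $g_s=1-sp+O(s^2p^2)$ and $spd\le1/\log n$. Thus $g_s^n\le e^{-s(d-o(1))}$ uniformly in $s$, and (4) is at most $3(16\lambda)^s/s!$. ∎

## 8. Proofs of Theorems 1 and 2

We first record a lower bound. Among $m$ given rows of $Q$, consider the events "column $j$ vanishes", of probability $(1-p)^m$, and "rows $i$ and $i'$ agree", of probability $1/B$. Two events of the first kind are negatively correlated. Two events of the second kind are independent. Events of different kinds intersect with probability $(1-p)^{m-1}/B$.

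So each pairwise intersection has probability at most twice the product of the two probabilities. By Bonferroni's inequality, any collection of these events whose probabilities sum to $\Lambda$ satisfies
$$
\mathbb P(\text{at least one occurs})\ge\Lambda-\Lambda^2. \tag{5}
$$

### Proof of Theorem 2

Here $\lambda,\kappa\to0$. Propositions 10 and 12, with $s_0=2$, give
$$
\mathbb P\big(A+Q\text{ is singular, and neither }\mathcal P\text{ nor }\mathcal F_1\text{ occurs}\big)=o(\lambda+\kappa). \tag{6}
$$
The upper bound now follows from Lemma 11 and the bound on $\mathbb P(\mathcal F_1)$.

For the lower bound, let the last column of $A$ be $e_1-d\mathbf 1$, and let its other columns be zero. Then $(A+Q)\mathbf 1=e_1$. If a column $j<n$ of $Q$ vanishes in rows $2,\dots,n$, then $e_j-Q_{1j}\mathbf 1$ is a nonzero kernel vector of $A+Q$. If two of the rows $2,\dots,n$ of $Q$ agree, then $A+Q$ is again singular. Apply (5) with
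$$
\Lambda=(n-1)(1-p)^{n-1}+\binom{n-1}2\Big/B. \qquad ∎
$$

### Proof of Theorem 1

Take $A=0$ and $w=\mathbf 1$, and let $W$ be the number of zero columns of $Q$. By passing to subsequences, we may assume that $\lambda$ converges in $[0,\infty]$.

**Case $\lambda\to0$.** Then $d-\log n\to\infty$. The event $\mathcal P$ says that two rows agree, and $\mathcal F_1$ says that some column is constant. An all-ones column occurs with probability at most $np^n\le n/B=o(\kappa)$. By (6), the probability that $Q$ is singular with no zero column and no equal rows is $o(\lambda+\kappa)$. By (5) and the union bound, a zero column or a pair of equal rows occurs with probability $(1+o(1))(\lambda+\kappa)$. This proves the theorem in this case.

**Case $\lambda\to\infty$.** Negative correlation gives $\operatorname{Var}W\le\lambda=\mathbb EW$. So $W>0$ with probability $1-o(1)$.

**Case $\lambda\to\lambda_0\in(0,\infty)$.** Then $d-\log n\to-\log\lambda_0$ and $\kappa\to0$. For each fixed $s$,
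$$
\mathbb E\binom Ws=\binom ns\big(1-sp+O(p^2)\big)^n\longrightarrow\frac{\lambda_0^s}{s!}.
$$
So $W$ converges to a Poisson variable of mean $\lambda_0$. It remains to show that $\operatorname{corank}Q=W$ with probability $1-o(1)$.

Always $\operatorname{corank}Q\ge W$. If the inequality is strict, there is a nonzero kernel vector $v$ supported on the nonzero columns. It is not constant on those columns, because every row sums to $d$. Reset its coordinates at the zero columns to one of the values it takes at the nonzero columns. Then $v$ is still a kernel vector, and $u(v)$ modulo $3$ is nonconstant on the nonzero columns.

By Proposition 10 and Lemma 11, a spread kernel vector exists with probability $o(1)$. If $v$ is not spread, subtract the most frequent residue from $u(v)$, and then set the coordinates at the zero columns to zero. This gives $u'\in\mathbb F_3^n$ with $Qu'\in\mathbb F_3\mathbf 1$, whose support consists of $s$ nonzero columns, where $1\le s\le\delta n$.

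Fix $s$. If $Qu'\ne0$, then every row meets the support of $u'$. The probability that this happens for some support of size $s$ is at most $n^s(sp)^n=o(1)$. If $Qu'=0$, then no row meets the support exactly once, and some row meets it at least twice. The probability that this happens for some support of size $s$ is at most
$$
n^s\cdot n(sp)^2\cdot\big(1-sp+O(p^2)\big)^{n-1}=O(d^2/n)=o(1).
$$
Using these bounds for $s<s_0$ and Proposition 12 for $s\ge s_0$, we obtain
$$
\limsup_{n\to\infty}\mathbb P(\operatorname{corank}Q>W)\le3\sum_{s\ge s_0}\frac{(16\lambda_0)^s}{s!}.
$$
Letting $s_0\to\infty$ completes the proof. ∎
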